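\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\para}[1]{\paragraph*{#1}}
\DeclareMathOperator{\rank}{rank}

\title{Can Voronoi Diagrams Survive Failures?\\
Almost Optimal Fault-Tolerant Distance Oracles\\ for Undirected Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Voronoi diagrams give exact distance oracles for planar graphs with almost linear space and subpolynomial query time. This guarantee was lost as soon as a single edge could fail: all known oracles with subpolynomial query time used $n^{2-o(1)}$ space. We show that in weighted undirected planar graphs any constant number $k$ of failures costs almost nothing.
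\begin{itemize}
\item For vertex and edge failures, we give an oracle of size $n^{1+o(1)}$ that reports the exact $s$-to-$t$ distance avoiding any $k$ given failures in $n^{o(1)}$ time. With this much space, the best query time was $\tilde O(\sqrt n)$ [SODA'19], even for $k=1$.
\item For edge failures alone, both $n^{o(1)}$ factors are at most $2^{O(\log^{2/3}n\log\log n)}$.
\item For general undirected graphs, we prove a restoration lemma for vertex failures. For every $\varepsilon>0$ there are $O(n^{\varepsilon})$ subgraphs such that every shortest path avoiding $k$ vertices consists of $O(1)$ single edges and shortest paths of these subgraphs.
\end{itemize}
Our main tool performs point location in a Voronoi diagram after failures, without ever updating the diagram. We build it by learning the diagram from a few sample queries, and then boosting the result so that it is correct on every query.
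\end{abstract}

\section{Introduction}

A \emph{distance oracle} is a data structure that reports the distance between any two vertices of a graph. In planar graphs, the exact version of this problem was transformed by \emph{Voronoi diagrams} (VDs). Cabello~\cite{Cabello} introduced them to compute the diameter in subquadratic time, a bound that was lowered to $\tilde O(n^{5/3})$~\cite{GKMSW} and recently to $\tilde O(n^{3/2})$~\cite{ZP}. Point location in VDs~\cite{CDW,GMWW} then led to exact oracles with $n^{1+o(1)}$ space and $\tilde O(1)$ query time~\cite{JACM}, which can now be built in $n^{1+o(1)}$ time~\cite{MP}.

All of these results concern a graph that never changes, and one deleted edge can alter an entire diagram. Abboud, Mozes and Weimann~\cite{AMW} identified the maintenance of VDs under updates as a central challenge. They showed how to repair a diagram after an edge deletion, in time proportional to the number of cells that border the affected cells, and used this to compute the diameter after each single edge failure. That number can be as large as the number of sites. So the following basic question remained: \emph{can VDs still answer distance queries almost for free after a few edges or vertices fail?}

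\subsection{Fault-Tolerant Distance Oracles}

A \emph{$k$-fault-tolerant distance oracle} receives two vertices $s,t$ and a set $F$ of at most $k$ vertices and edges, and returns the $s$-to-$t$ distance in $G-F$. Throughout, $k$ is a constant.

For one failure and a fixed source, Baswana, Lath and Mehta~\cite{BLM} achieved $\tilde O(n)$ space and $\tilde O(1)$ query time in planar graphs. For arbitrary sources, the best bounds known to us are those of Charalampopoulos, Mozes and Tebeka~\cite{CMT}, which also hold in directed planar graphs: $n^{k+1+o(1)}/q^{2k}$ space and $\tilde O(q)$ query time, for any $q\in[1,\sqrt n]$. At the fast end of this tradeoff planarity gives no advantage. In general graphs, $\tilde O(n^2)$ space already suffices for polylogarithmic queries with one or two failures~\cite{DTCR,DP}, and with $k$ edge failures if the graph is undirected and has polynomially bounded weights~\cite{DG} (see also~\cite{DR}). Near-linear space together with fast queries was available only for approximate distances~\cite{ACG,BCGMW}.

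Our main result removes the tradeoff in undirected planar graphs.

\begin{theorem}[Vertex and Edge Failures]\label{thm:main}
For every constant $k$, every undirected planar graph with $n$ vertices and non-negative edge lengths has an exact $k$-fault-tolerant distance oracle with $n^{1+O(1/\log\log n)}$ space and $n^{O(1/\log\log n)}$ query time.
\end{theorem}

\begin{theorem}[Edge Failures]\label{thm:edge}
If only edges fail, then the space can be reduced to $n\cdot 2^{O(\log^{2/3}n)}$ and the query time to $2^{O(\log^{2/3}n\log\log n)}$.
\end{theorem}

Both oracles are optimal up to $n^{o(1)}$ factors. Their query algorithms are deterministic and always correct, and they are constructed in $n^{O(k)}$ expected time. They also handle $O(1)$ arbitrary length changes and edge insertions given with the query: fail the changed edges, obtain the distances among $s$, $t$ and the endpoints involved, and run Dijkstra's algorithm on these $O(1)$ vertices.

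\para{Voronoi diagrams that need no repair.}
The shortest paths that leave a source $x$ are naturally ordered from left to right. Locating a target $t$ in a VD of $x$ amounts to finding the position of the $x$-to-$t$ path among $b$ fixed paths. We show (Theorem~\ref{thm:rank}) that $b\cdot n^{o(1)}$ words suffice to narrow this position down to a short list, \emph{simultaneously for all failure sets}.

We do not analyze how the diagram changes under failures. Instead we fix a distribution on queries, sample a few of them, and show that their paths can be trimmed so that they form a tree. The fundamental cycles of this tree then classify most other queries. This step uses two standard ideas from learning theory, Occam's razor~\cite{BEHW} and a simple form of boosting~\cite{Schapire}. Locating a target with cycles made of shortest paths goes back to~\cite{CDW,GMWW}, and treating the failures along a fixed path separately goes back to~\cite{BLM}.

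\subsection{Restoring Paths After Vertex Failures}

We need short descriptions of shortest paths in $G-F$. For edge failures they are provided by the restoration lemma of Afek et al.~\cite{Afek}: such a path consists of at most $k+1$ shortest paths of $G$ and at most $k$ single edges. For vertex failures this is false, as shown by a long path together with one failing vertex adjacent to all of it. We prove that a constant number of parts is still enough if we may use a few subgraphs of $G$.

\begin{theorem}[Restoration for Vertex Failures]\label{thm:restore}
Let $k$ be a constant, and let $G$ be an undirected graph, not necessarily planar, with positive lengths such that shortest paths in $G-F$ are unique for all sets $F$ of at most $k$ vertices. For every integer $L\ge1$ there is a family of $n^{k/L}2^{O(L)}\log^{O(1)}n$ induced subgraphs, including $G$, with the following property. Every shortest path in every such $G-F$ is a concatenation of $2^{O(L)}$ paths, each of which is a single edge or the unique shortest path between its endpoints in one of the subgraphs.
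\end{theorem}

The proof combines sampling at the scale of a slowly growing ball, familiar from approximate oracles~\cite{TZ}, with the removal of vertices that have many descendants in a forest. Hierarchies of a similar flavor were used for approximate distances under vertex failures~\cite{DGR}.

\para{What remains open.}
Unlike~\cite{CMT}, we need the graph to be undirected. Our preprocessing time is polynomial but far from linear, so we do not obtain faster algorithms for replacement diameter or for long sequences of updates.

\section{Preliminaries}\label{sec:prelim}

Lengths are integers that fit in $O(1)$ machine words, and hidden constants may depend on $k$. We use an integer parameter $L\ge1$ and set $\rho=\lceil n^{1/L}\rceil$. We call a quantity \emph{small} if it is at most $(2^L\rho\log n)^{O(1)}$. For a path $\pi$ we write $|\pi|$ for its length and $\pi[u,v]$ for its subpath between $u$ and $v$.

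\para{Normalization.}
We make $G$ connected by adding very long edges, and we discard loops. We subdivide every edge, so that $G$ is simple and an edge failure becomes a vertex failure. We attach a \emph{leaf} (a vertex of degree one) to every original vertex by an edge of length zero. We may then assume that the target $t$ is a leaf, and that $F=(f_1,\dots,f_k)$ is a tuple of exactly $k$ vertices, padded with some other leaf if necessary.

Finally, we multiply all lengths by a large polynomial and add independent random integers from $[1,n^{O(k)}]$. By the isolation lemma~\cite{MVV}, with high probability shortest paths are unique in every $G-F$, and this can be verified in $n^{O(k)}$ time. Original distances are recovered by rounding. The graph still has $O(n)$ vertices, and we reuse $n$ for their number.

A \emph{replacement path} is a shortest path in some $G-F$. Its subpaths are replacement paths too.

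\begin{observation}\label{obs:contacts}
The common vertices of two replacement paths can be partitioned into at most $(k+1)^2$ sets, called \emph{contacts}, each of which is the vertex set of a common subpath.
\end{observation}
\begin{proof}
Let $\pi$ be shortest in $G-F$ and $\sigma$ be shortest in $G-F'$. Group the common vertices by their component in $\pi-F'$ and their component in $\sigma-F$. If $u$ and $v$ are in one group, then both $\pi[u,v]$ and $\sigma[u,v]$ avoid $F\cup F'$, so they coincide by uniqueness.
\end{proof}

\para{Hierarchies.}
A \emph{hierarchy} of a plane graph is a sequence of nested partitions of its edges into \emph{pieces} of levels $0,\dots,L$. Pieces of level $0$ are single edges, and the only piece of level $L$ is the whole graph. Let $Q$ be a piece of level at least $1$. Its \emph{classes} are its children, together with the set of all edges outside $Q$. Let $B_Q$ be the set of vertices incident to two different classes, except that at level $1$ we let $B_Q$ contain all endpoints of edges of $Q$. A \emph{wedge} is a maximal cyclic run of edges of one class around a vertex of $B_Q$. Let $b_Q\ge|B_Q|$ be the number of wedges.

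Every plane graph with $O(n)$ edges has a hierarchy in which $\sum_Q b_Q^2$ is $n$ times a small factor. To see this, replace each vertex by a path to get maximum degree three, and apply Frederickson's $r$-division~\cite{Frederickson} recursively, with $r=O(\rho^i)$ at level $i$. A piece of level $i$ then has $O(\rho)$ children, each with $O(\rho^{(i-1)/2})$ boundary vertices. Now drop the added edges. Every change of class around a vertex is adjacent to a boundary vertex, so $b_Q=O(\rho^{(i+1)/2})$. The bound follows because there are $2^{O(L)}\rho^{L-i}$ pieces of level $i$.

A \emph{state} is a pair $(x,Q)$ with $x\in B_Q$. A \emph{step} from $(x,Q)$ is specified by a path from $x$ to some $x'\in B_Q$ and by the class of an edge $e'$ incident to $x'$. It leads to
\begin{itemize}
\item $(x',\text{parent of }Q)$, if $e'$ is outside $Q$;
\item $(x',Q')$, if $Q$ has level at least $2$ and $e'$ is in its child $Q'$;
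\item $(x'',Q)$, if $Q$ has level $1$ and contains $e'=x'x''$. In this case the step \emph{crosses} $e'$.
\end{itemize}
In each case the new pair is a state. Suppose that $x$ precedes an edge $e$ on a path $\pi$. The \emph{step towards $e$} follows $\pi$ to the last vertex $x'\in B_Q$ that precedes $e$, and takes $e'$ to be the edge of $\pi$ after $x'$.

\begin{observation}\label{obs:steps}
Repeatedly stepping towards $e$ crosses $e$ within $2L$ steps.
\end{observation}
\begin{proof}
No vertex between $e'$ and $e$ is in $B_Q$, so these two edges are in the same class. Hence the steps go up until $e\in Q$, and then go down through the pieces containing $e$. At level $1$ both endpoints of $e$ are in $B_Q$, so $e'=e$.
\end{proof}

We use the failure-free oracle as a black box. The following is its general tradeoff with both parameters set to $L$.

\begin{theorem}[\cite{JACM}]\label{thm:static}
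An $n$-vertex planar graph with non-negative lengths has an exact distance oracle with $O(L^2n^{1+2/L})$ space and $O(2^LL\log^2n\log\log n)$ query time, constructible in polynomial time.
\end{theorem}

\section{A Restoration Lemma for Vertex Failures}\label{sec:restore}

This section proves Theorem~\ref{thm:restore}. Let $c=8k+11$ and $\alpha=kc^L$.

\para{Thinning a subgraph.}
Given an induced subgraph $G'$, draw $j$ and $j'$ independently and uniformly from $\{0,\dots,\lceil\log_2n\rceil+1\}$. Make each vertex of $G'$ a \emph{root} independently with probability $2^{-j}$. Compute a shortest path forest of $G'$ that connects each vertex to a nearest root, leaving out components with no root. Delete every vertex that has at least $2^{j'}$ descendants in this forest, counting itself.

\begin{lemma}\label{lem:thin}
Let $\pi$ be a shortest path of $G-F$ that is contained in $G'$ and is cut into $\alpha$ consecutive segments of positive length. Suppose that no segment is the unique shortest path between its endpoints in $G'$. Then with probability at least $\delta=\Omega(n^{-1/L}/\log^2n)$, thinning deletes a vertex of $F$ and leaves some segment intact.
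\end{lemma}
\begin{proof}
Let $d$ denote distance in $G'$. Say that a vertex $v$ \emph{serves} a subpath $S=\pi[p,q]$ if $d(p,v)+d(v,q)\le|S|$. In that case $v$ also serves every subpath of $\pi$ containing $S$, and every vertex of $S$ is within distance $|S|$ of $v$. Moreover, if $\pi[z,z']$ contains three consecutive subpaths $A,M,B$ and $v$ serves both $A$ and $B$, then
\begin{equation}\label{eq:save}
d(z,v)+d(v,z')\le|\pi[z,z']|-|M|.
\end{equation}

For each segment, $G'$ has another path with the same endpoints that is no longer. That path must meet $F$, so the segment is served by a vertex of $F$. Thus some $v\in F$ serves at least $c^L$ segments. Merge consecutive segments into $c^L$ \emph{blocks}, each served by $v$.

\emph{Choosing a scale.} Let $R_0=\pi$. For $i<L$, cut $R_i$ into $c$ \emph{parts} with equally many blocks. In order, these are $4k+1$ left parts, a part $A$, seven middle parts, a part $B$, and $4k+1$ right parts. Let $R_{i+1}$ be the shortest middle part. Write $\ell_i=|R_i|$, so $\ell_{i+1}\le\ell_i/7$, and let $n_i$ be the number of vertices within distance $3\ell_i$ of $v$. Since $n\ge n_0\ge\dots\ge n_L\ge1$, we can fix $i<L$ with $n_i\le n^{1/L}n_{i+1}$.

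With probability $\Omega(1/\log n)$ we have $1/(4n_i)<2^{-j}\le1/(2n_i)$. Given this, with probability at least $n_{i+1}2^{-j}(1-2^{-j})^{n_i}\ge n^{-1/L}/8$ there is exactly one root $o$ within distance $3\ell_i$ of $v$, and it satisfies $d(o,v)\le3\ell_{i+1}$. Assume that this happens. Every vertex of $R_i$ is at distance less than $2\ell_i$ from $o$ and more than $2\ell_i$ from every other root, so it lies in the tree of $o$.

\emph{One side hangs below $F$.} Suppose that a vertex $z$ of a left part of $R_i$ and a vertex $z'$ of a right part both have tree paths to $o$ that avoid $F$. By~\eqref{eq:save}, with $M$ the union of the middle parts, these two paths have total length at most
\[
d(z,v)+d(v,z')+6\ell_{i+1}\le|\pi[z,z']|-7\ell_{i+1}+6\ell_{i+1}.
\]
This contradicts the optimality of $\pi$ in $G-F$. By symmetry, we may therefore assume that every vertex of the right parts has an ancestor in $F$.

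\emph{Few parts are hit.} Let $f$ be a vertex of $F$ with the most descendants. With probability $\Omega(1/\log n)$ their number lies in $[2^{j'},2^{j'+1})$. Then $f$ is deleted, and the deleted descendants of any one vertex of $F$ lie on a single downward path. Group the deleted vertices of the right parts by their nearest ancestor in $F$. Two vertices $z,z'$ of one group are joined by a downward tree path that avoids $F$, so $d(z,z')=|\pi[z,z']|$. By~\eqref{eq:save}, $\pi[z,z']$ does not contain three whole parts. Hence each group meets at most four parts. There are at most $k$ groups, so one of the $4k+1$ right parts is intact, and it contains a segment.
\end{proof}

\para{The family.}
A \emph{run} starts from $G_0=G$ and thins $k$ times, producing $G_1,\dots,G_k$. Fix $F$ and a shortest path of $G-F$ that is cut into $\alpha^k$ segments of positive length. We claim that with probability at least $\delta^k$, some segment is a unique shortest path in some $G_i$.

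Suppose that $G_i$ contains $\alpha^{k-i}$ consecutive segments and at most $k-i$ vertices of $F$, as is the case for $i=0$. If $i=k$, then $G_k$ is a subgraph of $G-F$ and we are done. Otherwise, merge these segments into $\alpha$ groups of equal count. If some group is a unique shortest path in $G_i$, then so are its segments. If not, Lemma~\ref{lem:thin} gives the supposition for $i+1$ with probability at least $\delta$. This proves the claim.

There are $n^{O(\alpha^k)}$ choices of $F$ and of a segmented path. So with high probability, the subgraphs produced by $O(\delta^{-k}\alpha^k\log n)$ independent runs succeed for all of them. These subgraphs form our family.

\para{Correctness.}
Call a path \emph{good} if it is a unique shortest path in a member of the family. Given a replacement path, repeatedly cut off its longest good prefix together with one more edge, until the remainder is good. None of the segments we cut off is good, so there are fewer than $\alpha^k$ of them. The path thus consists of at most $2\alpha^k=2^{O(L)}$ good paths and single edges. This can be verified for all replacement paths in $n^{O(k)}$ time. Theorem~\ref{thm:restore} follows.

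\section{Fault-Tolerant Point Location}\label{sec:location}

\para{Overview.}
Fix a source $x$. If the paths of all queries from $x$ formed a tree, then a few fundamental cycles would reveal the position of a path from its endpoint alone (Section~\ref{sec:tree}). Two paths can violate this only if a failure of one lies on the other. For a given distribution on queries, we make this event rare by cutting each path short just as it starts to run over likely failures. We then have to guess where the cut was made. We show that after a constant number of refinements, it is made either at the target or at a known vertex next to a failure (Section~\ref{sec:learn}).

\para{Links.}
Turn each subgraph of Theorem~\ref{thm:restore} into a length function on all of $G$, by making the missing edges very long and breaking any remaining ties with a finer perturbation. Call the resulting graphs $H_1,\dots,H_m$, where $H_1=G$. A \emph{geodesic} is the shortest path $\pi_a(p,q)$ between two vertices in some $H_a$. Subpaths of geodesics are geodesics.

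Fix a triangulation $G^+$ of the plane graph $G$. Its new edges are used only for drawing curves. A \emph{link} is a geodesic or a single edge of $G^+$, and it takes $O(1)$ words to name. By Theorem~\ref{thm:restore}, every replacement path is a concatenation of at most $K=2^{O(L)}$ links. Both $m$ and $K$ are small.

\para{The left-to-right order.}
We order the simple paths that start at $x$ as follows. A path precedes its proper extensions. Two paths that diverge at a vertex are ordered by their next edges, clockwise from the edge on which they arrived (at $x$, from a fixed edge). The paths that have a given prefix $P$ form an interval of this order that begins with $P$.

A \emph{query} is a pair $q=(t,F)$ such that $t\ne x$ is a leaf and $G-F$ contains an $x$-to-$t$ path. Its \emph{query path} $\pi_q$ is the shortest such path. Given query paths $\sigma_1<\dots<\sigma_b$, called \emph{references}, let $\rank(P)$ be the number of references $\sigma_i\le P$. The goal of this section is the following.

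\begin{theorem}[Point Location]\label{thm:rank}
For any source $x$ and any $b$ references, there is a data structure of size $b$ times a small factor with the following guarantee. On any input $(t,F)$ it returns a list of $(\log n)^{O(L)}$ numbers, in time $(\log n)^{O(L)}$ times a small factor. If $q=(t,F)$ is a query, then the list contains $\rank(\pi_q)$. All these data structures share one copy of the data structure of Lemma~\ref{lem:links}.
\end{theorem}

\subsection{Which Side of a Link?}

Fix a spanning tree of the dual of $G^+$, rooted at the outer face. For a face $\varphi$ and a walk $Z$, let $\chi_\varphi(Z)$ be the parity of the number of times that $Z$ crosses the root path of $\varphi$. This is additive modulo $2$ under concatenation. If $Z$ is a simple cycle, then $\chi_\varphi(Z)=1$ exactly when $Z$ encloses $\varphi$.

\begin{lemma}\label{lem:links}
There is a data structure of size $n$ times a small factor that answers the following in small time for any link $\lambda$: whether a given vertex lies on $\lambda$, which of two vertices of $\lambda$ comes first, and the value $\chi_\varphi(\lambda)$ for a given face $\varphi$.
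\end{lemma}
\begin{proof}
A single edge needs only an ancestor test in the dual tree. We treat each $H_a$ separately and write $\pi(p,q)$ for its shortest paths. The first two questions are answered by Theorem~\ref{thm:static}, since $v$ lies on $\pi(p,q)$ exactly when $d(p,v)+d(v,q)=d(p,q)$.

For the third, replace every vertex by a path of very short edges, so that degrees are at most three. This preserves the faces, the uniqueness of shortest paths, and $\chi$. Give each oriented edge of $G^+$ an integer \emph{area}, negated on reversal, so that the areas sum to $1$ counterclockwise around every bounded face. This is done by processing the dual tree from its leaves. The total area of a simple cycle is then positive if the cycle is counterclockwise, and negative otherwise.

\emph{Random access to a geodesic.} Take a hierarchy of $H_a$. For every state $(y,Q)$ store the tree of shortest paths from $y$ to $B_Q$, keeping only the vertices of $B_Q$ and the branching vertices. For each of these, record the number of edges and the area of its path from $y$. This takes $O(\sum_Q|B_Q|^2)$ space.

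Let $e$ be the $i$-th edge of $\pi(p,q)$, or its last edge if it has fewer than $i$. If $y$ precedes $e$, then the stored vertices that lie on $\pi(y,q)$ before $e$ form a root path of the stored tree, and membership in this root path is tested with $O(1)$ distance queries. The tree has degree at most three, so a centroid search finds the end of the root path with $O(\log n)$ tests. This gives the last vertex of $B_Q$ before $e$, and testing its neighbors gives the next edge. We can thus step towards $e$. By Observation~\ref{obs:steps}, in small time we obtain $e$ and the area of $\pi(p,q)$ up to and including $e$.

\emph{Triangles.} Let $u$ be a vertex of $\varphi$, and let $\Delta(p,q)$ be the closed walk formed by $\pi(u,p)$, $\pi(p,q)$ and $\pi(q,u)$. Any two of these sides intersect in a subpath that ends at their shared corner. If some vertex lies on all three sides, then every edge is traversed equally often in both directions, so the area and $\chi_\varphi$ are both zero.

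Otherwise the three intersections are disjoint, and $\Delta(p,q)$ is a simple cycle $C$ with three tails, each traversed twice. The area is then nonzero and gives the orientation of $C$. The tail of $u$ meets $C$ only at the vertex $w$ where $\pi(u,p)$ and $\pi(u,q)$ diverge, and we find $w$ by binary search. The side of $C$ that contains $\varphi$ is now read from the cyclic order at $w$ of the two edges of $C$ and the last edge of the tail (or of $\varphi$ itself, if $w=u$). So we can compute $\chi_\varphi(\Delta(p,q))$.

\emph{Arbitrary geodesics.} Fix a vertex $o$. An edge lies on $\pi(o,p)$ and crosses the root path of $\varphi$ exactly when $p$ is below it in the shortest path tree of $o$ and $\varphi$ is below it in the dual tree. In preorder coordinates this says that the point $(p,\varphi)$ lies in a rectangle. Hence standard orthogonal range counting gives $\chi_\varphi(\pi(o,p))$ with $\tilde O(n)$ space and $\tilde O(1)$ time. Finally, as edge sets modulo $2$,
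\[
\pi(p,q)=\Delta(p,q)+\Delta(o,p)+\Delta(o,q)+\pi(o,p)+\pi(o,q).\qedhere
\]
\end{proof}

\subsection{Paths That Form a Tree}\label{sec:tree}

In this subsection and the next there are at most $\rho$ references. For every vertex $v$, fix an incident face $\varphi(v)$ of $G^+$.

\begin{definition}[Locator]
A \emph{locator} $h$ consists of a set $U\subseteq\{0,\dots,\rho\}$ and a collection of tests, at most one for each pair $\{i,j\}\subseteq U$. A test is a closed walk $Z$ of at most $2K+3$ links, together with an assignment of one parity to $i$ and of the other parity to $j$. Among any four elements of $U$, some pair must have a test. For a vertex $v$, we let $h(v)$ be the set of those $i\in U$ for which $\chi_{\varphi(v)}(Z)$ is the parity of $i$ in every test involving $i$.
\end{definition}

Two elements that have a test cannot both be in $h(v)$, so $|h(v)|\le3$. A locator has small size, and Lemma~\ref{lem:links} evaluates it in small time. If $\Lambda$ denotes the number of all locators, then $\ln\Lambda=O(\rho^2K\log(mn))$ is small.

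Two paths from $x$ are \emph{consistent} if they have the same prefix up to each of their common vertices.

\begin{lemma}\label{lem:locator}
Let $\mathcal P$ be a set of pairwise consistent replacement paths from $x$, none of which is a proper prefix of another. Then there is a locator $h$ such that $\rank(P)\in h(v)$ whenever $P\in\mathcal P$ ends at $v$.
\end{lemma}
\begin{proof}
The union of $\mathcal P$ is a tree. Extend it to a spanning tree $T$ by giving every other vertex its parent edge in the shortest path tree of $x$ in $G$. Every root path of $T$ has at most $K+1$ links. So every fundamental cycle of $T$ in $G^+$ equals, modulo $2$, a closed walk of at most $2K+3$ links. Let $T^*$ be the spanning tree of the dual of $G^+$ formed by the edges not in $T$.

Walking clockwise around $T$ lists all corners (vertex-face incidences) of $G^+$. Two consecutive corners belong to one face or to two faces adjacent in $T^*$. Associate with a path $P\in\mathcal P$ ending at $v$ the corner of $\varphi(v)$ at $v$. No endpoint is a proper ancestor of another, so these corners appear in the left-to-right order of their paths.

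Let $U$ be the set of ranks that occur. For $i\in U$, let $A_i$ be the shortest interval of the list that contains the corners of all paths of rank $i$. These intervals are disjoint, and the faces that have a corner in $A_i$ form a subtree $S_i$ of $T^*$. If $S_i$ and $S_j$ are disjoint, then some edge of $T^*$ separates them, and we take its fundamental cycle as the test of $\{i,j\}$.

Suppose that four ranks have no test among them. Their subtrees intersect pairwise, and hence share a face. This face has a corner in each of four disjoint intervals, which is impossible since it is a triangle.
\end{proof}

\subsection{Learning a Distribution of Queries}\label{sec:learn}

\begin{lemma}\label{lem:weak}
Fix at most $\rho$ references and a distribution $\mu$ on queries. There is a data structure of small size that returns $O(1)$ numbers in small time on any input, such that for $q\sim\mu$ these numbers include $\rank(\pi_q)$ with probability at least $1/2$.
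\end{lemma}

The rest of this subsection proves the lemma. Set
\[
\kappa=(k+1)^2,\qquad R=k\kappa+1,\qquad \beta=\frac1{2(k+R)},\qquad N=\Big\lceil\frac{\ln(4\Lambda)}{\beta}\Big\rceil,\qquad \theta=\frac1{4k\kappa N^2}.
\]
Note that $N$ and $1/\theta$ are small. A subpath $J$ of a query path is \emph{uniform} if every reference either contains $J$ as a subpath or is vertex-disjoint from it. Subpaths of a uniform path are uniform. By Observation~\ref{obs:contacts}, the vertices of any query path can be partitioned into $O(\rho)$ uniform subpaths.

\para{The construction.}
We build a decision tree. At each node, every index $j\in\{1,\dots,k\}$ is either \emph{free} or \emph{confined} to a uniform subpath $I_j$ of some query path, which we call the \emph{road} of $j$. In the latter case, all queries that reach the node have $f_j\in I_j$. At the root all indices are free. Let $\nu$ be $\mu$ conditioned on reaching the node. Nodes reached with probability zero are not built.

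\begin{enumerate}
\item \textbf{Confining.} For each free $j$, pick query paths greedily. As long as some query path $\sigma$ satisfies
\[
\Pr\nolimits_\nu[\,f_j\text{ lies on }\sigma\text{ and on no path already picked for }j\,]>\beta\theta,
\]
pick it. At most $1/(\beta\theta)$ paths are picked for $j$. Partition each of them into uniform subpaths. If some free $f_j$ lies on a subpath picked for $j$, then the query moves to a child in which $j$ is confined to that subpath. When there are several choices, it takes the first.

If the remaining queries have probability less than $\beta$, we abandon them. Otherwise, let $\nu'$ be $\nu$ conditioned on remaining. For every free $j$ and every query path $\sigma$ we have
\begin{equation}\label{eq:free}
\Pr\nolimits_{\nu'}[f_j\in\sigma]\le\theta.
\end{equation}

\item \textbf{Cutting.} For each confined $j$, partition the vertices of $I_j$ greedily into $O(1/\theta)$ subpaths called \emph{cells}. Each cell is a single vertex or contains $f_j$ with $\nu'$-probability at most $\theta$. The endpoints of all cells are the \emph{markers}. For a query $q$, let $P_q$ be the prefix of $\pi_q$ that ends at its first marker, or all of $\pi_q$ if it has no marker. Let $y_q$ be the last vertex of $P_q$. We store the locator $h$ given by Claim~\ref{clm:occam} below.

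Each remaining query then moves to the child in which every confined $I_j$ is replaced by the cell $I'_j$ that contains $f_j$. A query stops after its $R$-th cutting.
\end{enumerate}

\begin{claim}\label{clm:occam}
There is a locator $h$ with $\Pr_{q\sim\nu'}[\rank(P_q)\notin h(y_q)]\le\beta$.
\end{claim}
\begin{proof}
Suppose that $P_q$ and $P_{q'}$ reach a common vertex $w$ along different prefixes, and that the prefix of $P_q$ is no longer than the other. By uniqueness, it contains a failure of $q'$. That failure is not $w$, so it lies on $P_q-y_q$.

Fix $q$ and draw $q'\sim\nu'$. A free failure of $q'$ lies on $P_q-y_q$ with probability at most $\theta$, by~\eqref{eq:free}. For a confined index $j$, Observation~\ref{obs:contacts} shows that $P_q-y_q$ meets $I_j$ in at most $\kappa$ subpaths. They contain no marker, so each lies in the interior of one cell, and the probability is at most $\kappa\theta$.

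Now draw $N$ independent queries from $\nu'$. With probability at least $1-N^2k\kappa\theta=3/4$, their paths $P_q$ are pairwise consistent. None is a proper prefix of another, because each ends at its first marker or at a leaf. Lemma~\ref{lem:locator} then gives a locator that is correct on all $N$ samples. On the other hand, the probability that some locator with error above $\beta$ is correct on all samples is at most $\Lambda e^{-\beta N}\le1/4$. So with probability at least $1/2$ we obtain the required locator.
\end{proof}

\para{The output.}
In a cutting, the \emph{guards} of a query are the endpoints of $I_j$ and of $I'_j$ over all confined $j$. There are at most $4k$ guards, and they are determined by $F$. For each marker $y$ and each $i$ such that $y$ lies on $\sigma_{i+1}$, we store the largest index $i^+(y)$ of a reference that agrees with $\sigma_{i+1}$ up to $y$. In every cutting that the query goes through, we output $h(t)$. For every guard $y$ and every $i\in h(y)$, we also output $i$ and, if it is defined, $i^+(y)$.

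\para{Size and running time.}
A query visits at most $k+R=O(1)$ nodes, and each node has a small number of children. Roads are stored as sequences of links, so Lemma~\ref{lem:links} decides whether a failure lies on a given subpath of a road. Hence the size and the query time are small, and $O(1)$ numbers are output.

\para{Correctness.}
At each node, a query is abandoned or misclassified by the locator with conditional probability at most $\beta$. So with probability at least $1-(k+R)\beta=1/2$, a query $q\sim\mu$ goes through $R$ cuttings and all their locators are correct on it. Say that a cutting \emph{resolves} $q$ if $y_q=t$ or $y_q$ is a guard. The next two claims complete the proof of Lemma~\ref{lem:weak}.

\begin{claim}
If a cutting resolves $q$ and its locator is correct on $q$, then $\rank(\pi_q)$ is output.
\end{claim}
\begin{proof}
If $y_q=t$, then $P_q=\pi_q$ and we are done. Otherwise $y=y_q$ is an endpoint of a uniform path $J$ that contains a failure $f_j$ of $q$. Let $i=\rank(P_q)$, so $i\in h(y)$. If no reference has $P_q$ as a prefix, then $\rank(\pi_q)=i$.

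Now consider a reference with prefix $P_q$. It contains $y$, and hence contains $J$ as a subpath. Since $P_q$ avoids $f_j$, the reference must continue from $y$ along $J$ to $f_j$. So the references with prefix $P_q$ are $\sigma_{i+1},\dots,\sigma_{i^+(y)}$, and they share a longer prefix that ends at $f_j$. This longer prefix is not a prefix of $\pi_q$. Therefore $\pi_q$ precedes all of these references or follows all of them, and its rank is $i$ or $i^+(y)$.
\end{proof}

\begin{claim}
A query $q$ that goes through $R$ cuttings is resolved by one of them.
\end{claim}
\begin{proof}
Suppose not. In each cutting, $y_q$ is then an endpoint of a cell of some $I_j$. It is not a guard, so it is an interior vertex of $I_j$ and lies outside $I'_j$. It also lies in one of the at most $\kappa$ contacts of $\pi_q$ with the road of $j$. Since $R>k\kappa$, two cuttings have the same index $j$ and the same contact.

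Let $y$ be the vertex $y_q$ of the earlier cutting, and let $C$ be its cell $I'_j$. Let $y'$ be the vertex $y_q$ of the later cutting, and let $I\subseteq C$ be its path $I_j$. Then $y$ is outside $C$, while $y'$ is an interior vertex of $I$. So an endpoint of $C$ and an endpoint of $I$ both lie strictly between $y$ and $y'$ on the road. The first is a marker of the earlier cutting, and the second is a marker of the later one.

The road between $y$ and $y'$ is a subpath of $\pi_q$, because they are in the same contact. So whichever of $y$ and $y'$ comes later on $\pi_q$ is preceded by a marker of its own cutting. This contradicts the definition of $y_q$.
\end{proof}

\subsection{From Most Queries to All Queries}

We now prove Theorem~\ref{thm:rank}. Suppose first that $b\le\rho$. Apply Lemma~\ref{lem:weak} to the uniform distribution on all queries, remove the queries on which it succeeds, and repeat. There are at most $n^{k+1}$ queries and each round removes at least half of them, so $O(\log n)$ rounds suffice. The union of the resulting lists has size $O(\log n)$ and contains the rank of every query.

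For larger $b$, build a search tree. Its root holds $\rho$ evenly spaced references, and the references in each gap between them are handled recursively. The tree has at most $b$ nodes and depth $O(\log_\rho b)=O(L)$, as $b\le n^{k+1}$. At each node we store the data structure above for the references of that node. On input $(t,F)$ we descend into every gap that is listed. This visits $(\log n)^{O(L)}$ nodes, and one branch ends at the correct rank.

All distributions that we use are uniform on explicit sets of queries. So each greedy choice can be made by enumeration, and each locator can be sampled and verified, in $n^{O(k)}$ expected time.

\section{The Distance Oracle}\label{sec:oracle}

It remains to prove Theorems~\ref{thm:main} and~\ref{thm:edge}. The idea is to follow the replacement path through a hierarchy of $G$, using point location to guess each step.

\para{The data structure.}
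Fix a state $(x,Q)$ and a query path $\pi$ from $x$ to $t$. Let $x'$ be the last vertex of $\pi-t$ that is in $B_Q$ and for which $\pi[x,x']$ is a geodesic. It exists because $x$ itself qualifies. The \emph{label} of $\pi$ is the step specified by $\pi[x,x']$ and by the class of the edge that follows $x'$ on $\pi$.

For each $a\in\{1,\dots,m\}$ and each wedge at a vertex $z\in B_Q$, consider the paths that begin with $\pi_a(x,z)$ and continue with an edge of that wedge. They form at most two intervals of the left-to-right order. The label of a query path is determined by which of these sets contain it. So the order splits into $O(mb_Q)$ intervals, on each of which the label is constant.

From every such interval that contains a query path, take the first query path as a reference. A query path of rank $i$ then has the label of $\sigma_i$. We store the data structure of Theorem~\ref{thm:rank} for these references. We also store the label of each reference and the length in $G$ that this step travels. We do this for every state, and we store Lemma~\ref{lem:links} once.

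\para{The query.}
Given $s,t$ and $F$ with $s,t\notin F$, start from a state $(s,Q)$ where $Q$ has level $1$. In a state $(x,Q)$ with $x\ne t$, use Theorem~\ref{thm:rank} to obtain a list of labels. Use Lemma~\ref{lem:links} to discard those whose step visits a vertex of $F$. Try each remaining step recursively, up to depth $2LK$. Return the smallest total length of a branch that reaches $t$, or $\infty$ if there is none.

\para{Correctness.}
Every branch traces a walk in $G-F$, so the answer is never too small. Let $\pi$ be the shortest $s$-to-$t$ path in $G-F$. Whenever $x\ne t$ lies on $\pi$, the list contains the label of $\pi[x,t]$, and this step is not discarded. Consider the branch that always takes this step. It advances along $\pi$.

Write $\pi$ as a concatenation of at most $K$ links. Let $e$ be the last edge of the link that the branch is about to traverse or is traversing. If $z$ lies between $x$ and $e$, then $\pi[x,z]$ is a geodesic, as it is trivial or a subpath of a geodesic link. So the vertex $x'$ of the label either lies beyond $e$ or is the last vertex of $B_Q$ before $e$. In the first case the step completes the link. In the second case it is the step towards $e$. By Observation~\ref{obs:steps}, the link is completed within $2L$ steps. Hence the branch reaches $t$ within $2LK$ steps, with total length $|\pi|$.

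\para{Space and running time.}
The total number of references is $O(m\sum_Qb_Q^2)$, so the space is $n$ times a small factor. The construction takes $n^{O(k)}$ expected time. The recursion has branching $(\log n)^{O(L)}$ and depth $2LK$, so a query takes time
\[
(2^Ln^{1/L}\log n)^{O(1)}\cdot(\log n)^{O(L^2K)}.
\]

For Theorem~\ref{thm:main}, take $L=\lceil\gamma\log\log n\rceil$, where $\gamma=\gamma(k)>0$ is small enough that $K=2^{O(L)}=O(\sqrt{\log n})$. Small quantities are then $n^{O(1/\log\log n)}$. The second factor is $2^{O(\sqrt{\log n}\,(\log\log n)^3)}$, which is smaller still.

For Theorem~\ref{thm:edge}, allow only subdivision vertices and leaves to fail, and define replacement paths and queries accordingly. For a path between two other vertices, the failure of such a vertex is equivalent to deleting one of its edges. So the restoration lemma of Afek et al.~\cite{Afek} replaces Theorem~\ref{thm:restore}, with $m=1$ and $K=2k+1$, and nothing else changes. Take $L=\lceil\log^{1/3}n\rceil$. Small quantities are then $2^{O(\log^{2/3}n)}$, and the second factor is $2^{O(\log^{2/3}n\log\log n)}$.

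\end{document}
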